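\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}\newcommand{\FF}{\mathbb F}\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathbf A}\newcommand{\M}{\mathbf M}\newcommand{\bt}{\mathbf t}
\newcommand{\fo}{\mathfrak o}\newcommand{\fp}{\mathfrak p}
\newcommand{\cB}{\mathcal B}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}\newcommand{\cY}{\mathcal Y}
\newcommand{\ve}{\varepsilon}\newcommand{\e}{\mathrm e}\newcommand{\N}{\mathrm N}
\newcommand{\Nloc}{N_{\mathrm{loc}}}
\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Br}{Br}
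\DeclareMathOperator{\frob}{Frob}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[Locally soluble fibres and multiple fibres]{Locally soluble fibres on fibrations with a multiple fibre and a quadratic non-split fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the order of magnitude of the number of everywhere locally soluble fibres in a family over the projective line which has one fibre of arbitrary multiplicity $m\geq2$ and one further non-split fibre above a quadratic point. The splitting fields are unrestricted, and the vertical Brauer group gives the only obstruction. In particular, we count the values of $a^2+b^{2m}$ whose prime factors all lie in a Chebotarev set, answering a question of Browning, Lyczak and Smeets. The main input is a trilinear estimate with a power saving, proved using the matrix Chernoff inequality.
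\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Following Browning, Lyczak and Smeets \cite{BLS}, call a dominant morphism $\pi:X\to\PP^1$ over $\QQ$ a \emph{standard fibration} if $X$ is smooth, proper and geometrically irreducible and the generic fibre is geometrically integral. This paper is about lower bounds for
\[
\Nloc(\pi,B)=\#\{t\in\PP^1(\QQ): X_t(\A_\QQ)\neq\emptyset,\ H(t)\leq B\},
\]
where $H$ is the naive height. For a closed point $D$, let $m_D$ be the least multiplicity of a component of $\pi^{-1}(D)$, and let $S_D$ be the set of geometric components of that multiplicity. Write $\delta_D(\pi)$ for the proportion of elements of the absolute Galois group of the residue field that have a fixed point on $S_D$, and put $\Delta(\pi)=\sum_D(1-\delta_D(\pi))$. A fibre is \emph{pseudo-split} if $m_D=\delta_D(\pi)=1$. Split fibres are pseudo-split.

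When every $m_D$ is $1$, Loughran and Smeets \cite{LS} proved that $\Nloc(\pi,B)\ll B^2(\log B)^{-\Delta(\pi)}$, and Loughran and Matthiesen \cite{LM} showed that this is sharp if the non-split fibres lie above rational points and some smooth fibre is everywhere locally soluble. Producing one such fibre is the business of the fibration method; see \cite{HW,HWW}, and \cite{AW} for recent work involving a quadratic point.

Suppose now that there is a unique multiple fibre, lying above $\infty$, with $m_\infty=m$. Then \cite[Thm.~1.2]{BLS} gives
\begin{equation}\label{eq:BLS}
\Nloc(\pi,B)\ll \frac{B^{1+1/m}}{(\log B)^{\Delta(\pi)}},
\end{equation}
and \cite[Conj.~1.5]{BLS} predicts that this is the true order. The lower bounds in \cite{BLS} ignore a finite set of places, and only one of them, \cite[Thm.~7.8]{BLS}, allows a non-split fibre above an irrational point. There $m=3$, the point is quadratic, and it is essential that the fibre is split by a cyclic cubic field. We shall treat every $m$, every quadratic point and every splitting field, taking all places into account.

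\subsection{The order of magnitude}

The multiple fibre can impose power residue conditions, and so we need a refinement of $\delta_\infty(\pi)$. Let $Z$ be the set of smooth points of $\pi^{-1}(\infty)_{\mathrm{red}}$ lying on a component of multiplicity $m$. Locally along $Z$ we have $1/t=\epsilon x^m$, where $x$ is an equation for $Z$ and $\epsilon$ is a unit. The equations $T^m=\epsilon$ glue to a $\mu_m$-torsor $\tilde Z\to Z$. Let $\delta^*_\infty(\pi)$ be the proportion of elements of $\mu_m\rtimes\Gal(\bar\QQ/\QQ)$ fixing a geometric component of $\tilde Z$. Then $0<\delta_\infty^*(\pi)\leq\delta_\infty(\pi)$, with equality on the right if $\mu_m$ preserves each component. If the reduced fibre is smooth, both numbers are $1$. Indeed, $\tilde Z$ is then a fibre of the normalised pullback along $t=s^m$, and so is geometrically connected.

Let $X(\A_\QQ)^{\mathrm{vert}}$ be the set of adelic points orthogonal to $\Br X\cap\pi^*\Br\QQ(t)$. The following is our main result.

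\begin{thm}\label{t:main}
Let $\pi:X\to\PP^1$ be a standard fibration with $m_\infty=m\geq2$. Let $D$ be a closed point of degree $2$ with $m_D=1$, and assume that the fibres away from $\infty$ and $D$ are pseudo-split. If $X(\A_\QQ)^{\mathrm{vert}}=\emptyset$, then no smooth fibre above a rational point is everywhere locally soluble. Otherwise, for large $B$, we have
\[
\Nloc(\pi,B)\asymp\frac{B^{1+1/m}}{(\log B)^{2-\delta_\infty^*(\pi)-\delta_D(\pi)}}.
\]
Given $(x_p)\in X(\A_\QQ)^{\mathrm{vert}}$, the lower bound persists if $t$ is confined to neighbourhoods of $\pi(x_p)$ at finitely many places.
\end{thm}

In the unobstructed case, \eqref{eq:BLS} is therefore sharp exactly when $\delta^*_\infty(\pi)=\delta_\infty(\pi)$. Passing to a double cover gives a result for two multiple fibres. Write $\delta_{1,K}(\pi)$ for the analogue of $\delta_1(\pi)$ formed with the absolute Galois group of $K$.

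\begin{cor}\label{c:two}
Let $m\geq2$. Let $\pi$ be a standard fibration whose fibres above $0$ and $\infty$ have smooth support and multiplicities $2$ and $2m$. Assume that $m_1=1$ and that the fibres away from $0,1,\infty$ are pseudo-split. Let $K=\QQ(\sqrt c)$ be a quadratic field such that some smooth fibre above $c\,\QQ^{\times2}$ is everywhere locally soluble. Then
\[
\Nloc(\pi,B)\gg B^{\frac12+\frac1{2m}}(\log B)^{\delta_{1,K}(\pi)-1}.
\]
\end{cor}

This matches the upper bound in \cite[Thm.~1.3]{BLS} whenever the minimum there is attained at $c$.

\subsection{The polynomial $a^2+b^{2m}$}

The example in \cite{BLS} rests on a result of Friedlander and Iwaniec \cite[Thm.~11.31]{FI10}, which counts the values of $a^2+b^6$ composed of primes that split in a cyclic cubic field. In \cite[\S1.2]{BLS} the authors ask for a non-Galois analogue. We obtain one for all fields and all exponents.

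\begin{thm}\label{t:cheb}
Let $m\geq2$, let $F/\QQ$ be a finite Galois extension, and let $C\subset\Gal(F/\QQ)$ be a union of conjugacy classes containing the identity. Let $\partial$ be the density of the primes with $\frob_p\in C$ among the primes $p\equiv1\bmod4$. Then, for large $x$, the number of coprime $a,b\geq1$ with $a^2+b^{2m}\leq x$, such that every $p\mid a^2+b^{2m}$ is unramified in $F$ and has $\frob_p\in C$, is
\[
\asymp x^{\frac12+\frac1{2m}}(\log x)^{\partial-1}.
\]
\end{thm}

A sieve alone cannot control the large prime factors here, so bilinear information is needed. Friedlander and Iwaniec \cite{FI98} found it for $a^2+b^4$, and Merikoski \cite{Mer} for $a^2+h^2$ with $h$ in a set of $H^{1-\delta}$ integers up to $H$, for small $\delta$. Our sequences have only $x^{1/2+1/(2m)}$ terms up to $x$.

We factorise $b=b_0\lambda$, where $\lambda$ is a prime whose size is a small power of $b$, and fix $r=b_0^m$. The equation $\det(z,w)=r\lambda^m$ then breaks into many copies of a small problem, one for each lattice of index $r$. We cannot solve the small problem. However, if $z$ has a further prime factor of norm $p$, then Cauchy's inequality leads us to compare copies lying on sublattices of different indices $p$. These sublattices behave like independent random variables. The matrix Chernoff inequality replaces them by their average, positivity then replaces $p$ by an arbitrary integer, and the large sieve finishes the job.

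Several of these ideas have a history. The removal of divisibility conditions by comparison with a random model goes back to Tao \cite{Tao}, Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pil}. Dilation graphs were applied to Type II sums for shifted primes in \cite{OAI}; see also \cite{Lic} for a related determinant form. The congruence modulo a determinant in Section \ref{s:mean} comes from \cite{FI98}, and its treatment by Dirichlet characters is close to \cite{Mer}.

\subsection{Further questions}

We do not obtain an asymptotic formula. Our estimates see only integers with a divisor near their square root, and for the same reason they say nothing about primes. We are also unable to allow further non-split fibres beside the quadratic one. The use of Siegel's theorem makes our lower bounds ineffective.

\subsection{Summary of the paper}

Section \ref{s:aux} gathers tools. The trilinear estimate is Theorem \ref{t:tri}, proved in Section \ref{s:tri}. In Section \ref{s:frob} it is used to count quadratic integers subject to Frobenian conditions. Section \ref{s:local} gives the local solubility criterion and deduces the results stated above.

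\section{Auxiliary results}\label{s:aux}

We write $|x|$ for the sup norm on $\RR^2$, $\e(x)=e^{2\pi ix}$, $c_q(n)$ for the Ramanujan sum and $\tau$ for the divisor function. For a matrix, $\|A\|$ is the operator norm. Bounds involving $\ve$ hold for every $\ve>0$.

\subsection{Lattices of given index}

\begin{lemma}\label{l:lat}
Let $r\geq2$ be an integer and let $T\geq1$.
\begin{enumerate}
\item[(a)] A primitive $z\in\ZZ^2$ lies in exactly one lattice of index $r$, namely $\Lambda_r(z)=\{w:r\mid\det(z,w)\}$.
\item[(b)] There are $O(r\log r)$ lattices of index $r$, and $O(r^{1+\ve}T^{-2})$ of them contain a vector with $0<|z|\leq\sqrt r/T$.
\item[(c)] A symmetric convex body of area $A$ contains $O(1+A/\det\Lambda)$ primitive vectors of a plane lattice $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lattices of index $r$ have bases $(a,0),(b,r/a)$ with $a\mid r$ and $0\leq b<a$. Such a lattice contains $(h,0)$ if and only if $a\mid h$. This gives (a) and the first part of (b). It also shows that a vector of content $h$ lies in at most $h\tau(r)$ of the lattices, and there are $O(r/(Th)^2)$ such vectors to consider. In (c), either the body contains two independent lattice vectors, and then $O(A/\det\Lambda)$ lattice points in all, or it contains at most two primitive ones.
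\end{proof}

Fix $\eta>0$, let $r^\eta\leq L\leq r$ and put $N=L^2\sqrt r$. Let $\cM$ be the set of integer matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with
\[
ad-bc=r,\quad N<a\leq2N,\quad0<c\leq N,\quad(a,c)=1,\quad0\leq b<a.
\]
Each is determined by $(a,c)$ and has entries $O(N)$. Thus $\#\cM\asymp rL^4$.

\begin{lemma}\label{l:bases}
The following hold for large $r$.
\begin{enumerate}
\item[(a)] If $\Lambda=\Lambda_r(z)$ has no non-zero vector of length at most $\sqrt r/L$, then $\Lambda=\M\ZZ^2$ for some $\M\in\cM$.
\item[(b)] Let $n\leq N$ be coprime to $r$. Each matrix modulo $n$ of determinant $r$ is the reduction of a proportion $1/\#\mathrm{SL}_2(\ZZ/n\ZZ)+O(r^{-1/5})$ of $\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) it suffices to find a primitive vector of $\ZZ^2$ in $\Lambda\cap((N,2N]\times(0,N])$. Write a square-free $h$ as $h_1h_2$, with $h_1=(h,r)$. The lattice $\Lambda\cap h\ZZ^2$ has determinant $rh_1h_2^2$ and lies in $h_2\Lambda$. It misses the box if $h_2>2L^3$, and otherwise has $L^4/(h_1h_2^2)+O(L^3/h_2)$ points there. By M\"obius inversion the number of primitive vectors is at least $(2-\zeta(2))L^4\varphi(r)/r-O(r^\ve L^3)>0$.

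For (b), let the class have entries $a_0,b_0,c_0,d_0\in[0,n)$. For coprime $(a,c)\equiv(a_0,c_0)$ put $s=(r-ad_0+b_0c)/n$. The solutions of $ad-bc=r$ in the class have $b=b_0+nb'$ with $b'\equiv-s\bar c\bmod a$. So the matrix attached to $(a,c)$ is in the class exactly when
\[
\{-s\bar c/a\}<\frac{a-b_0}{an}=\frac1n+O\Big(\frac1N\Big).
\]
Fix $a=a_1a_2$, with $a_1\mid n^\infty$ and $(a_2,n)=1$, and write $c=c_0+nc'$. Let $1\leq j\leq N$. Complete the sum of $\e(js\bar c/a)$ over $c'$, and bound the factor modulo $a_1$ trivially. Modulo $a_2$ we have $s\bar c\equiv\bar nr\bar c+\bar nb_0$, so the other factor is a Kloosterman sum. Weil's bound \cite[Cor.~11.12]{IK} gives $O(N^\ve a_1a_2^{1/2}(jr,a_2)^{1/2})$, whose sum over $a$ is $O(N^{3/2+\ve})$.

By the Erd\H os--Tur\'an inequality, the number of matrices in the class is $1/n$ times the number of coprime $(a,c)\equiv(a_0,c_0)$, up to $O(N^{3/2+\ve})$. Since $(a_0,c_0,n)=1$, M\"obius inversion shows that the latter number is independent of the class, up to $O(N\log N)$. Averaging over the classes gives (b).
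\end{proof}

\subsection{The large sieve}

Let $\mathcal T$ be the set of points of order at most $J$ in $(\QQ/\ZZ)^2$. They are $J^{-2}$-separated. If $f$ is supported in a square of side $s\geq J^2$ and $\hat f(\bt)=\sum_xf(x)\e(\bt\cdot x)$, the large sieve \cite[Thm.~1]{Hux} gives
\begin{equation}\label{eq:LS}
\sum_{\bt\in\mathcal T}|\hat f(\bt)|^2\ll s^2\|f\|_2^2.
\end{equation}

\begin{lemma}\label{l:LS}
Let $f_1,f_2$ be supported in squares of side $s\geq J^2$ in $\ZZ^2$, and let $G_\ell$ be a function on $(\ZZ/\ell\ZZ)^\times$ for each $\ell\leq J$. Then
\[
\sum_{\ell,a}G_\ell(a)\sum_{x_2\equiv ax_1\bmod\ell}f_1(x_1)\overline{f_2(x_2)}
\ll s^2\|f_1\|_2\|f_2\|_2\max_\chi\sum_{\nu\mid\ell}\frac1{\ell^2}\Big|\sum_aG_\ell(a)\chi(a)\Big|,
\]
where $\chi$ runs over primitive Dirichlet characters and $\nu$ is the conductor of $\chi$.
\end{lemma}

\begin{proof}
The sum over $x_1,x_2$ is $\ell^{-2}\sum_{\ell\bt=0}\hat f_1(a\bt)\overline{\hat f_2(\bt)}$. The group $\hat\ZZ^\times$ acts on $\mathcal T$, so we may write $\hat f_i=\sum_\chi F_{i,\chi}$ on $\mathcal T$, with $F_{i,\chi}(a\bt)=\chi(a)F_{i,\chi}(\bt)$. Different characters give functions that are orthogonal on the $\ell$-torsion, and $F_{i,\chi}$ vanishes there unless $\nu\mid\ell$. Hence the left hand side is at most the stated maximum times $\sum_\chi\|F_{1,\chi}\|_2\|F_{2,\chi}\|_2$. Now apply Cauchy's inequality and \eqref{eq:LS}.
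\end{proof}

\subsection{Random matrices}

We use the following case of the matrix Chernoff inequality of Tropp \cite[Thm.~1.1]{Tro}.

\begin{lemma}\label{l:tropp}
Let $Y_i$ be finitely many independent random positive semi-definite $n\times n$ matrices, with $\|Y_i\|\leq\rho$ and $\|\sum_i\EE Y_i\|\leq\mu$. Then $\|\sum_iY_i\|\leq6\mu$, except with probability at most $n2^{-\mu/\rho}$.
\end{lemma}

\section{Trilinear sums via random matrices}\label{s:tri}

Let $K$ be a quadratic field, with norm $\N$ and ring of integers $\fo=\ZZ+\ZZ\omega$. Writing $\xi=u(\xi)+v(\xi)\omega$ identifies $\fo$ with $\ZZ^2$ and $K_\RR=K\otimes\RR$ with $\RR^2$. We have
\[
v(-z\bar w)=\det(z,w),\qquad\det(\xi z,\xi w)=\N(\xi)\det(z,w).
\]
Fix $0<\vartheta\leq1/100$, and then fix $c>0$ sufficiently small in terms of $\vartheta$. Let $r$ be a large integer and suppose that
\begin{equation}\label{eq:par}
r^{c/2}\leq L\leq r^c,\quad Q=L^\vartheta,\quad E=Q^{1/10},\quad U=\lfloor L/Q^{20}\rfloor,\quad L^{100}\leq P\leq L^{200}.
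\end{equation}
Let $\Pi$ be a set of $\varpi\in\fo$ with $|\varpi|\leq2\sqrt P$, whose norms are distinct primes in $[P,2P]$ not dividing $r$. Let $\alpha_z,\beta_w,\gamma_\varpi$ have modulus at most $1$. Assume that
\begin{itemize}
\item $\alpha_z=0$ unless $|z|\leq\sqrt{rL/P}$ and $\varpi z$ is primitive for all $\varpi\in\Pi$;
\item $\beta_w=0$ unless $|w|\leq\sqrt{rL}$ and $w$ is primitive.
\end{itemize}
For a Dirichlet character $\psi$, put
\[
R(n;\psi)=\sum_{\substack{\varpi\in\Pi,\ z,w\in\fo\\v(\varpi zw)=rn}}\gamma_\varpi\alpha_z\beta_w\,\psi(u(\varpi zw)),
\]
and write $R(n)=R(n;1)$. The major arc approximation to $R(y)$ is
\[
R^\sharp(y;Q,U)=\sum_nR(n)k(n-y),\qquad k(n)=\frac{1_{0<n\leq U}}U\sum_{q\leq Q}c_q(n).
\]
The aim of this section is to show that it is accurate for all but very few $y$.

\begin{thm}\label{t:tri}
Let $\cY\subset[L/E,L]$ be a set of powers of distinct primes. If $r$ is large in terms of $K,\vartheta,c$, then all but at most $5Q^{30}$ of the $y\in\cY$ satisfy
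\[
|R(y)-R^\sharp(y;Q,U)|\leq rLQ^{-1/3}\quad\text{and}\quad|R(y;\psi)|\leq rLQ^{-1/3},
\]
for every non-principal character $\psi$ modulo the prime dividing $y$.
\end{thm}

\subsection{Preliminary steps}

Suppose that the theorem fails. Write $\lambda_y$ for the prime dividing $y$, and discard those $y$ with $\lambda_y\leq Q$ or $\lambda_y\mid r$. There remains a set $\cY_0$ of at least $Q^{10}$ exceptions to the same inequality, lying in an interval $[y_0,y_0+U]$ with $y_0\in\cY_0$. Choose $\epsilon_y$ of modulus $1$ so as to make the offending quantities positive. In the \emph{untwisted case}, where the first inequality fails, put
\[
g(n)=\frac1{\#\cY_0}\sum_{y\in\cY_0}\epsilon_y\big(1_{n=y}-k(n-y)\big)
\]
and $\psi_n=1$. In the \emph{twisted case} omit the term $k(n-y)$, and let $\psi_y$ be an offending character. In both cases $g$ is supported on the integers in $[y_0,y_0+2U]$, and
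\begin{equation}\label{eq:g}
\|g\|_1\ll Q^2,\qquad\|g\|_2^2\ll Q^{-10}.
\end{equation}
We shall reach a contradiction by proving that
\begin{equation}\label{eq:goal}
\Sigma:=\sum_ng(n)R(n;\psi_n)\ll r^{1+\ve}LQ^{-3/8}.
\end{equation}

The purpose of subtracting $k$ is recorded in the next result.

\begin{lemma}\label{l:g}
In the untwisted case, for any primitive character $\chi$ of conductor $\nu$,
\[
\sum_{h\geq1}\Big|\sum_ng(hn)\chi(n)\Big|^2\ll\frac{L^\ve\nu}Q.
\]
\end{lemma}

\begin{proof}
The inner sum is $\sum_ng(n)F(n)$, where
\[
F(n)=1_{h\mid n}\chi(n/h)=\frac1{h\mathfrak g}\sum_{j\bmod h\nu}\bar\chi(j)\e\Big(\frac{jn}{h\nu}\Big)
\]
and $\mathfrak g$ is a Gauss sum of modulus $\sqrt\nu$. Let $F_q$ collect the frequencies of exact denominator $q$, so that $F=\sum_{q\mid h\nu}F_q$ and $F_q=0$ for other $q$. Summing over complete periods gives
\begin{equation}\label{eq:kF}
\sum_nk(n-y)F(n)=\sum_{q\leq Q}F_q(y)+O(h\nu Q^3/U).
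\end{equation}
If $h\nu\leq Q$, it follows that $\sum_ng(n)F(n)\ll Q^4/U$, which is negligible.

For $h\nu>Q$ we treat the two parts of $g$ separately. The point masses contribute at most $1<\nu/Q$ to the sum of squares for $h=1$. They contribute $O(L^\ve/\#\cY_0)$ for $h>1$, since the $y$ are pairwise coprime.

Next, $F_q=0$ unless $\nu\mid q$. For $\nu\mid q\leq Q$ we have $(y,q)=1$, so $|h\mathfrak gF_q(y)|$ is at most the modulus of the Gauss sum of the character induced by $\bar\chi$ modulo $q$. This is at most $\sqrt\nu$, whence $|F_q(y)|\leq1/h$. Thus \eqref{eq:kF} is $O(L^\ve/h)$ when $h\nu\leq Q^{10}$. For larger $h\ll L$ we use the trivial bound $O(Q^2/h+Q^2/U)$. Squaring and summing gives the lemma.
\end{proof}

For primitive $z\in\fo$ define
\[
\phi(z)=\sum_ng(n)\sum_{\det(z,w)=rn}\beta_{-\bar w}\,\psi_n(u(-z\bar w)),
\]
and put $\phi(z)=0$ for all other $z\in K$. For each $n$ the vectors $w$ lie in a coset of $\ZZ z$, and there are none unless $|z|\gg\sqrt{rL}/E$. Hence $\phi(z)\ll EQ^2$.

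Let $\Omega\geq0$ be smooth and compactly supported, with $\Omega(x)\geq1$ for $|x|\leq1$. By Cauchy's inequality,
\[
|\Sigma|^2\ll\frac{rL}P\sum_z\Omega\Big(\frac z{\sqrt{rL/P}}\Big)\Big|\sum_\varpi\gamma_\varpi\phi(\varpi z)\Big|^2.
\]
Open the square. The diagonal contributes $O(rLE^2Q^4)$ to the sum over $z$. The rest is four times the average, over partitions $\Pi=I\sqcup J$, of the terms with $\varpi\in I$ and $\varpi'\in J$. Fix a partition giving the largest modulus, and put $\zeta=\varpi\varpi'z$. Then $|\zeta|\leq C_1\sqrt{rPL}$, where the constant $C_1$ is chosen so that this bound also holds for every $\varpi w$ with $\beta_{-\bar w}\neq0$. As $\varpi,\varpi'$ have coprime norms, $\zeta$ is primitive if and only if $\varpi z$ and $\varpi'z$ are.

The weight agrees with a fixed compactly supported smooth function of $\zeta/\sqrt{rPL}$, $\varpi/\sqrt P$ and $\varpi'/\sqrt P$, because the last two lie in a compact subset of $K_\RR^\times$. Fourier inversion therefore separates the variables at bounded cost. We obtain
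\begin{equation}\label{eq:cauchy}
|\Sigma|^2\ll\frac{rL}P\Big(rLE^2Q^4+\sum_\Lambda|\Sigma_\Lambda|\Big),
\end{equation}
where $\Lambda$ runs over the lattices $\Lambda_r(z)$ and
\[
\Sigma_\Lambda=\sum_\zeta\e(\bt_0\cdot\zeta)\,\overline{\sum_{\varpi\in I}\gamma'_\varpi\phi(\zeta/\varpi)}\,\sum_{\varpi\in J}\gamma'_\varpi\phi(\zeta/\varpi)
\]
for some $\bt_0\in\RR^2$ and $|\gamma_\varpi'|\leq1$. Here $\zeta\in\Lambda$ is primitive in $\fo$, with $|\zeta|\leq C_1\sqrt{rPL}$. Lemma \ref{l:lat}(c) gives the trivial bound
\begin{equation}\label{eq:triv}
\Sigma_\Lambda\ll r^\ve PLE^2Q^4.
\end{equation}

We now pass to coordinates. For $\M\in\cM$ let
\[
\cB_\M=\{x\in\RR^2:|\M x|\leq C_1\sqrt{rPL}\}.
\]
Let $\cB$ be any one of these parallelograms. It has area $4C_1^2PL$, it contains $[-L^{40},L^{40}]^2$, and it lies in $[-L^{110},L^{110}]^2$. Let $\|\cdot\|_\cB$ be the norm with unit ball $\cB$, so that
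\begin{equation}\label{eq:det}
\det(x,x')\ll PL\|x\|_\cB\|x'\|_\cB.
\end{equation}
Let $V$ be the set of primitive vectors of $\ZZ^2$ in $\cB$.

We index $\Pi$ by the primes $p=\N\varpi$. For any $\M\in\cM$, not necessarily the one defining $\cB$, put
\[
\Gamma_p=\{x\in\ZZ^2:\M x\in\varpi\fo\},\qquad\mathbf b(x,x')=u(-\M x\cdot\overline{\M x'}).
\]
Thus $\Gamma_p$ has index $p$ and $\mathbf b$ is bilinear. Let $A_p$ be the matrix with rows indexed by $x\in V$ and columns by $x'\in\ZZ^2\cap\cB$, whose entry is
\[
g(n)\psi_n(\mathbf b(x,x'))\bar\psi_n(p),\qquad n=\det(x,x')/p,
\]
if $x\in\Gamma_p$ and $x'$ is a primitive vector of $\Gamma_p$, and is zero otherwise. Let $A_I$ be formed by placing the $A_p$ with $p\in I$ side by side, and define $A_J$ likewise. Let $\Theta_\bt$ be the diagonal matrix $(\e(\bt\cdot x))_{x\in V}$.

\begin{lemma}\label{l:coord}
If $\Lambda=\M\ZZ^2$ and $\cB=\cB_\M$, then $\Sigma_\Lambda\ll r^\ve PL\sup_\bt\|A_I^*\Theta_\bt A_J\|$.
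\end{lemma}

\begin{proof}
Write $\zeta=\M x$. If $w$ occurs in $\phi(\zeta/\varpi)$, then $\det(\zeta,\varpi w)=prn$. So $\varpi w=\M x'$, where $x'$ is primitive in $\Gamma_p$ and $\det(x,x')=pn$. Moreover, $\mathbf b(x,x')=p\,u(-(\zeta/\varpi)\bar w)$. Hence $\gamma'_\varpi\phi(\zeta/\varpi)=(A_pf_p)(x)$, for a vector $f_p$ with $\|f_p\|_2^2\ll L$ by Lemma \ref{l:lat}(c).

Finally, $\M x$ is primitive if and only if $x$ is primitive and no prime factor of $r$ divides $\M x$. The last condition is detected by $\sum_{h\mid r}\mu(h)1_{h\mid\M x}$, and each indicator is an average of additive characters of $x$.
\end{proof}

\subsection{Application of the large sieve}\label{s:mean}

With $\cB$ fixed, the $A_p$ depend only on the reductions of $\M$ modulo the primes $p$ and $\lambda_y$. In the \emph{random model} these reductions are independent and uniformly distributed among matrices of determinant $r$. Each $\Gamma_p$ is then uniform among the $p+1$ lattices of index $p$. We condition on the reductions modulo the $\lambda_y$, and write $\EE$ for the average over the $\Gamma_p$.

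\begin{lemma}\label{l:mean}
We have $\|\sum_p\EE(A_pA_p^*)\|\ll L^\ve E/Q$.
\end{lemma}

\begin{proof}
Let $\Omega_1,\Omega_2$ be Lipschitz functions with values in $[0,1]$, equal to $1$ on $[1,2]$ and $[0,1]$, and supported on $[1/2,3]$ and $[-2,2]$, respectively. Let $f$ be a function on $V$ with $\|f\|_2=1$. By positivity it suffices to show that
\begin{equation}\label{eq:form}
\sum_{d}\Omega_1\Big(\frac dP\Big)\sum_{[\ZZ^2:\Gamma]=d}\ \sum_{x'\in\Gamma}\Omega_2(\|x'\|_\cB)\Big|\sum_{x\in\Gamma}f(x)g(n)\psi_n(\mathbf b(x,x'))\bar\psi_n(d)\Big|^2
\end{equation}
is $O(L^\ve PE/Q)$, where $n=\det(x,x')/d$ and $d$ runs over all positive integers. By \eqref{eq:det} we may assume that $\|x\|_\cB\gg1/E$ on the support of $f$.

Open the square. The terms $x_1=x_2$ give $O(PE\|g\|_2^2)$. The terms $x_1=-x_2$ vanish, since $g$ is supported on positive integers. For the others, put $\Delta=\det(x_1,x_2)=d\ell$, so that $0<|\ell|\ll L$. The equations $\det(x_i,x')=dn_i$ are equivalent to
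\begin{equation}\label{eq:x'}
\ell x'=n_1x_2-n_2x_1.
\end{equation}
Now $\ell\mid\Delta$ if and only if $x_2\equiv ax_1\bmod\ell$ for a unit $a$, which is unique. The vector $x'$ is then integral if and only if $n_2\equiv an_1\bmod\ell$, in which case it lies in $\Lambda_d(x_1)$. The remaining part of \eqref{eq:form} is therefore
\begin{equation}\label{eq:off}
\sum_{\ell,a}\ \sum_{n_2\equiv an_1}g(n_1)\overline{g(n_2)}\sum_{x_2\equiv ax_1}f(x_1)\overline{f(x_2)}\,\Omega_1\Big(\frac\Delta{\ell P}\Big)\Omega_2(\|x'\|_\cB)\,\Psi,
\end{equation}
where the congruences are modulo $\ell$ and $\Psi$ is the product of the character values.

We first simplify the weights. Given $\ell,a,n_1,n_2,x_1$, the vector $x'$ is determined modulo $n_1$. So there are $O(PL/n_1^2)=O(PE^2/L)$ choices of $x_2$ with $\|x'\|_\cB\leq3$, and the same holds with the indices interchanged. There are at most $(n_1,\ell)$ choices of $a$. By \eqref{eq:g}, the terms with $|\ell|\leq L_1$ and $\|x'\|_\cB\leq3$ have total modulus $O(L^{\ve-1}L_1PE^2Q^4)$, even without the weights. At a cost of $O(L^\ve PE^2Q^{-6})$ we may thus discard $|\ell|\leq L/Q^{10}$, and alter the arguments of $\Omega_1,\Omega_2$ by $O(Q^{-10})$.

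Cut $\ZZ^2$ into squares of side $s=\lceil L^4\rceil$. In each square meeting the support of $f$, choose a point of that support. Consider two such squares, with chosen points $z_1,z_2$, and let $f_1,f_2$ be the restrictions of $f$. Since $U/|\ell|\leq Q^{-10}$, we may replace the product of the weights by
\[
W_\ell=\Omega_1\Big(\frac{\det(z_1,z_2)}{\ell P}\Big)\Omega_2\Big(\frac{y_0\|z_2-z_1\|_\cB}{|\ell|}\Big).
\]
This vanishes unless $|\ell|\asymp\ell_0$, where $\ell_0=1+|\det(z_1,z_2)|/P$. We claim that the two squares contribute
\begin{equation}\label{eq:claim}
\ll\frac{L^\ve s^2}{Q\ell_0}\|f_1\|_2\|f_2\|_2
\end{equation}
to \eqref{eq:off}. The set of $x\in2\cB$ with $|\det(z_1,x)|\leq T$ has area $O(ET)$. So the sum of $s^2/\ell_0$ over either square, with the other fixed, is $O(PE\log L)$. Hence the claim implies the lemma. In proving it we treat the two signs of $\ell$ separately, and write $\ell$ for $|\ell|$.

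\emph{The untwisted case.} Apply Lemma \ref{l:LS} with $G_\ell(a)=W_\ell\sum_{n_2\equiv an_1}g(n_1)\overline{g(n_2)}$. Sorting by $h=(n_1,\ell)=(n_2,\ell)$, we find that
\[
\sum_aG_\ell(a)\chi(a)=W_\ell\sum_{h\nu\mid\ell}\frac{\varphi(\ell)}{\varphi(\ell/h)}\Big|\sum_{(n,\ell/h)=1}g(hn)\bar\chi(n)\Big|^2
\ll L^\ve W_\ell\sum_{h\nu\mid\ell}h\Big|\sum_ng(hn)\bar\chi(n)\Big|^2.
\]
The last step is M\"obius inversion, in which only divisors of $\ell/h$ coprime to $\nu$ appear. The sum of $\ell^{-2}$ over multiples $\ell\asymp\ell_0$ of $h\nu$ is $O(1/(h\nu\ell_0))$. Thus \eqref{eq:claim} follows from Lemma \ref{l:g}.

\emph{The twisted case.} For fixed $\ell,a,n_1,n_2$, the sum over $x_1,x_2$ is trivially $O(s^2\ell^{-2}\|f_1\|_2\|f_2\|_2)$. This suffices for $n_1=n_2$, by \eqref{eq:g} and the bound $(n_1,\ell)$ for the number of $a$.

Suppose that $n_1\neq n_2$, with associated primes $\lambda_i$ and characters $\psi_i$. Then $\lambda_1\lambda_2$ is coprime to $\ell$ and $a$ is unique. Reducing \eqref{eq:x'} modulo $\lambda_1$ gives
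\[
\psi_1(\mathbf b(x_1,x'))\bar\psi_1(d)=\psi_1(-n_2\mathbf b(x_1,x_1))\bar\psi_1(\Delta),
\]
and similarly for $\psi_2$. After bounded factors are absorbed into $f_1,f_2$, the kernel is $1_{x_2\equiv ax_1}\bar\psi_1(\Delta)\psi_2(\Delta)$. The matrix $\psi_i(\det(x_1,x_2))$ on $\FF_{\lambda_i}^2$ has norm at most $\lambda_i^{3/2}$, because rows with non-proportional indices are orthogonal. By the Chinese remainder theorem, the kernel has norm
\[
\ll\Big(\frac s{\ell\lambda_1\lambda_2}\Big)^2(\lambda_1\lambda_2)^{3/2}\leq\frac{s^2}{\ell^2Q}
\]
on our two squares. Since $\|g\|_1=1$ in this case, \eqref{eq:claim} follows again.
\end{proof}

\subsection{Application of the Chernoff inequality}

\begin{lemma}\label{l:random}
Fix $\cB$ and $\bt$. In the random model we have $\|A_I^*\Theta_\bt A_J\|\leq6Q^{-4/5}$, except with probability $L^{O(1)}2^{-Q}$.
\end{lemma}

\begin{proof}
By \eqref{eq:det}, a non-zero entry of $A_p$ has $\|x\|_\cB,\|x'\|_\cB\gg1/E$. Both vectors are primitive in $\Gamma_p$, so each value of $n$ occurs $O(E)$ times in each row and column. Hence $\|A_p\|\ll EQ^2$. Moreover, the diagonal entry of $A_pA_p^*$ at $x$ is $O(EQ^{-10})$, and vanishes unless $x\in\Gamma_p$.

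The key observation is that, for $p'\neq p$, the restriction of $A_{p'}A_{p'}^*$ to $V\cap\Gamma_p$ is diagonal. Indeed, if $x_1,x_2\in V\cap\Gamma_p\cap\Gamma_{p'}$, then $pp'$ divides $\det(x_1,x_2)\ll PL$. So $x_2=\pm x_1$, and the entry at $(x,-x)$ is zero.

Put $\Theta=\Theta_\bt$, $\mu=Q^{-4/5}$, $C_I=\EE(A_IA_I^*)$ and $C_J=\EE(A_JA_J^*)$. Lemma \ref{l:mean} gives $\|C_I\|,\|C_J\|\leq\mu$. For $p\in I$ let
\[
Y_p=C_J^{1/2}\Theta^*A_pA_p^*\Theta C_J^{1/2}.
\]
Then $\|\sum_p\EE Y_p\|\leq\mu^2$. By the key observation and the bound $\sum_{p'}1/p'\leq1$,
\[
\|Y_p\|=\|A_p^*\Theta C_J\Theta^*A_p\|\ll E^3Q^{-6}.
\]
Lemma \ref{l:tropp} shows that $\|A_I^*\Theta C_J\Theta^*A_I\|=\|\sum_pY_p\|\leq6\mu^2$, outside an event of acceptable probability. By the case $n=1$ of that lemma, we may also assume that no $x\in V$ lies in more than $Q$ of the $\Gamma_p$ with $p\in I$.

Fix these lattices. For $p\in J$ let $Y_p=A_I^*\Theta A_pA_p^*\Theta^*A_I$. We have just seen that $\|\sum_p\EE Y_p\|\leq6\mu^2$, and the key observation gives
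\[
\|Y_p\|=\|A_p^*\Theta^*A_IA_I^*\Theta A_p\|\ll E^3Q^{-5}.
\]
A second application of Lemma \ref{l:tropp} yields $\|A_I^*\Theta A_J\|^2=\|\sum_pY_p\|\leq36\mu^2$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:tri}}

Fix $\cB$ and $\bt$, put $G=A_I^*\Theta_\bt A_J$, and let $j$ be a fixed positive integer. The exponents $O(1)$ below are absolute. By Lemma \ref{l:random}, the mean of $\tr(GG^*)^j$ in the random model is $O_j(L^{O(1)}Q^{-8j/5})$.

This trace is a sum of $L^{O(j)}$ products of $4j$ entries of the $A_p$ or their conjugates, with coefficients of modulus $1$. Each product depends only on $\M$ modulo an integer of size $L^{O(j)}$, coprime to $r$. By Lemma \ref{l:bases}(b), the average of the trace over $\cM$ differs from its mean in the model by $O_j(L^{O(j)}r^{-1/5})$. If $c$ is small in terms of $j$, it follows that $\|G\|>Q^{-3/4}$ for a proportion $O_j(L^{O(1)}Q^{-j/10})$ of $\cM$.

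The matrix $G$ depends on $\cB$ only through $\ZZ^2\cap\cB$. There are $L^{O(1)}$ possibilities for this set, since half-planes cut out $O(n^2)$ subsets of any $n$ points. Also, $G$ is periodic in $\bt$ with Lipschitz constant $L^{O(1)}$, so it is enough to consider $L^{O(1)}$ values of $\bt$. Take $j$ large in terms of $\vartheta$. Then all but $O(r/L)$ of the $\M\in\cM$ satisfy $\|G\|\ll Q^{-3/4}$ for every $\cB$ and every $\bt$, and in particular for $\cB=\cB_\M$.

By Lemmas \ref{l:lat}(b), \ref{l:bases}(a) and \ref{l:coord}, we have $\Sigma_\Lambda\ll r^\ve PLQ^{-3/4}$ for all but $O(r/L)$ lattices. For the others we use \eqref{eq:triv}. Now \eqref{eq:cauchy} gives \eqref{eq:goal}, and the theorem is proved.\qed

\subsection{Shrinking the major arcs}

The main term will be evaluated by a Siegel--Walfisz theorem, so we need to reduce $Q$ and enlarge $U$.

\begin{lemma}\label{l:shrink}
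Suppose that $a_{z'}=\sum_{\varpi z=z'}\gamma_\varpi\alpha_z$ is bounded by $1$ and supported on $|z'|\leq Z\sqrt r$, and that $\beta$ is supported on $|w|\leq W\sqrt r$, where $Z,W\leq\sqrt L$. Let $y\in[L/E,L]$ be an integer with no prime factor up to $Q$, such that $y\asymp ZW$. Let $1\leq Q_0\leq Q$ and $U_0=\lfloor y/Q_0^{13}\rfloor$. Then
\[
R^\sharp(y;Q,U)=R^\sharp(y;Q_0,U_0)+O(ryQ_0^{-1/2}\log r).
\]
\end{lemma}

\begin{proof}
We have $R(n)=\sum_{\det(z,w)=rn}a_zb_w$, with $b_w=\beta_{-\bar w}$. Split this according to $\Lambda=\Lambda_r(z)$. For $n\geq y$ we need $|z|\gg Z\sqrt r$, so each $\Lambda$ contributes $O(Z^2(1+W/Z))=O(L)$. By Lemma \ref{l:lat}(b), the lattices with a non-zero vector shorter than $\sqrt r/Q^3$ contribute $O(ry/Q)$ to either side. It suffices to prove that each remaining lattice contributes $O(yQ_0^{-1/2})$ to the difference.

Rescale $\Lambda$ to have determinant $1$, and take a positively oriented basis of length $O(Q^3)$. We use it to give coordinates $x,x'\in\ZZ^2$ to $z,w$. For any interval $\mathcal I$,
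\begin{equation}\label{eq:vol}
\operatorname{vol}\{(z,w):z\ll Z,\ w\ll W,\ \det(z,w)\in\mathcal I\}\ll y|\mathcal I|.
\end{equation}
Cut $\ZZ^2$ into squares of side $s=\lceil Q^2\rceil$. On a relevant pair of squares the determinant varies by $O(Q^5\sqrt L)=O(UQ^{-25})$.

We first remove the terms with $q>Q_0$. By \eqref{eq:vol}, the pairs of squares meeting the boundary of the region $y<\det\leq y+U$ contribute $O(y/Q)$, and $O(yU/s^4)$ pairs lie inside it. For each of the latter we need
\begin{equation}\label{eq:mid}
\sum_{x,x'}a_xb_{x'}\sum_{Q_0<q\leq Q}c_q(\det(x,x')-y)\ll s^4Q_0^{-1/2}.
\end{equation}
As $x$ is primitive, the character $x'\mapsto\e(j\det(x,x')/q)$ has exact order $q$ when $(j,q)=1$. By Cauchy's inequality and the dual of \eqref{eq:LS}, the square of the left hand side is
\[
\ll s^4\sum_{Q_0<q\leq Q}\ \sum_{h\in(\ZZ/q\ZZ)^\times}c_q(1-h)\sum_{x_2\equiv hx_1\bmod q}a_{x_1}\bar a_{x_2},
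\]
where we used $(y,q)=1$. The sum $\sum_hc_q(1-h)\chi(h)$ is the squared modulus of a Gauss sum, so is at most $\nu$. Since $\sum_{q>Q_0,\,\nu\mid q}\nu/q^2\ll1/Q_0$, Lemma \ref{l:LS} gives \eqref{eq:mid}.

It remains to replace $U$ by $U_0$. For each $q\leq Q_0$, split $x,x'$ into classes modulo $q$. This removes the Ramanujan sums at the cost of a factor $Q_0^6$ in all. Extend the coefficients to step functions on the cells of $\Lambda$. By \eqref{eq:vol}, each normalised sum may be replaced by an integral, with error $O(yQ^{-25})$. After scaling by $Z$ and $W$ we have bounded functions $F,G$ with bounded support. Let $\rho$ be the density of the image of $F(z)G(w)\,dz\,dw$ under $\det$. The two integrals are $ZW$ times averages of $\rho$ over intervals of length $O(Q_0^{-13})$ starting at $y/ZW$. So it is enough to show that
\begin{equation}\label{eq:holder}
\rho(t)-\rho(t')\ll|t-t'|^{1/2}\qquad(t,t'\asymp1).
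\end{equation}
Let $e_\theta=(\cos\theta,\sin\theta)$, and let $F_\theta(t)$ be the integral of $F$ along the line $\det(z,e_\theta)=t$. Then
\[
\rho(t)=\iint G(\varrho e_\theta)F_\theta(t/\varrho)\,d\varrho\,d\theta,
\]
where we may restrict to $\varrho\asymp1$. Plancherel's theorem in polar coordinates gives $\iint|\hat F_\theta(\eta)|^2|\eta|\,d\eta\,d\theta\ll1$. The part of $F_\theta$ with frequencies above $T$ thus has $L^2$ norm $O(T^{-1/2})$, and the derivative of the rest has $L^2$ norm $O(T^{1/2})$. Hence $\rho(t)-\rho(t')\ll T^{-1/2}+T^{1/2}|t-t'|$, which gives \eqref{eq:holder}.
\end{proof}

\section{Quadratic integers with Frobenian conditions}\label{s:frob}

Let $m\geq2$ and let $F/\QQ$ be a finite Galois extension containing $K$. Let $M$ be an even integer, divisible by all primes ramified in $F$, such that the maximal abelian subextension of $F/K$ lies in the narrow ray class field of modulus $M$. We fix the following data.
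\begin{itemize}
\item A union of conjugacy classes in $\Gal(F/K)$, containing the identity and of density $\delta$. Let $\cP$ be the corresponding set of primes $\fp\nmid M$ of $K$.
\item For each $p\nmid M$, a union $\cU_p$ of cosets of $\FF_p^{\times m}$ in $\FF_p^\times$. We assume that $\kappa_p=\#\cU_p/(p-1)$ equals $\kappa(\frob_p)$, for a class function $\kappa$ on $\Gal(F/\QQ)$ with $\kappa(1)>0$ and mean $\delta'$.
\end{itemize}
Put $\kappa_s=\prod_{p\mid s}\kappa_p$ and $\cL=\log B$. Implied constants may depend on all fixed data. This section contains the proofs of the following two results.

\begin{prop}\label{p:lower}
Let $\xi_0\in\fo$ be primitive with $v(\xi_0)>0$, and suppose that $v(\xi_0)\equiv v_0\bmod M$ for a positive divisor $v_0$ of $M$. Let $\ve_0>0$. For large $B$ there are $\gg B^{1+1/m}\cL^{\delta+\delta'-2}$ primitive elements $\xi=\xi_0\xi'$, with $\xi'\in\fo$, such that
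\begin{enumerate}
\item[(i)] $|\xi'-B|\leq\ve_0B$, $\xi'\equiv1\bmod M$, and every prime dividing $\xi'$ lies in $\cP$;
\item[(ii)] $v(\xi)=v_0b^m$ with $(b,M)=1$, and $u(\xi)\in\cU_p$ for all $p\mid b$.
\end{enumerate}
\end{prop}

\begin{prop}\label{p:upper}
There are $O(B^{1+1/m}\cL^{\delta+\delta'-2})$ primitive $\xi=u+v\omega$, with $|\xi|\leq B$ and $v>0$, that satisfy the following conditions at all primes not dividing $M$:
\begin{enumerate}
\item[(i)] if $\fp\,\|\,\xi$ then $\fp\in\cP$;
\item[(ii)] if $p\mid v$ then $p^m\mid v$, and if $p^m\,\|\,v$ then $up^m/v\in\cU_p$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{p:upper}]
Write $v=v'b^m$, where $b$ is the product of the $p\nmid M$ with $p^m\,\|\,v$. Then $v'$ is $(m+1)$-full away from $M$. Given $v$, the integer $u$ lies in at most $\kappa_bb$ classes modulo $b\leq\sqrt B$. Each $\fp\notin\cP$ of prime norm $p\nmid vM$ excludes $p-1$ classes modulo $p^2$, and conjugate primes exclude different ones. Selberg's sieve and Chebotarev's theorem leave $O(\kappa_bB\cL^{\delta-1}(v/\varphi(v))^2)$ values of $u$.

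The usual upper bound for non-negative multiplicative functions \cite[Thm.~III.3.5]{Ten} gives
\[
\sum_{b\leq x}\kappa_b\Big(\frac b{\varphi(b)}\Big)^2\ll x(\log2x)^{\delta'-1}.
\]
Take $x=(B/v')^{1/m}$, and note that $\sum_{v'}v'^{\,\ve-1/m}$ converges for small $\ve$.
\end{proof}

\subsection{Prime elements and small factors}

Let $K_\RR^+$ be the identity component of $K_\RR^\times$. Let $\cG$ be the set of $\varpi\in\fo\cap K_\RR^+$ with $\varpi\equiv1\bmod M$, whose norm is a prime splitting completely in $F$. These generate primes of $\cP$. Put
\[
\cH_f=\ker\big((\fo/fM)^\times\to(\fo/M)^\times\big).
\]

\begin{lemma}\label{l:SW}
There is $c_1>0$ with the following property. Fix $A>0$ and a compact set $\mathcal K\subset K_\RR^+$. If $\mathcal D\subset x\mathcal K$ is convex, $f\leq(\log x)^A$ and $h\in\cH_f$, then
\[
\#\{\varpi\in\cG\cap\mathcal D:\varpi\equiv h\bmod fM\}=\frac{c_1}{\#\cH_f}\int_{\mathcal D}\frac{d\xi}{\log\N\xi}+O\Big(\frac{x^2}{(\log x)^A}\Big).
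\]
\end{lemma}

\begin{proof}
Smooth the boundary of $\mathcal D$ at a relative scale which is a large negative power of $\log x$. Then expand in Hecke characters $\Psi$ of $K$, normalised to be trivial on $\RR_{>0}$. Only those with conductor and infinity type of size $(\log x)^{O(1)}$ matter. A sum of $\Psi$ over primes splitting completely in $F$ is $1/[F:K]$ times a sum of $\Psi\circ\N_{F/K}$ over the degree one primes of $F$.

The Siegel--Walfisz theorem for Hecke characters, due to Mitsui \cite{Mit}, saves an arbitrary power of $\log x$ in such a sum unless $\Psi\circ\N_{F/K}$ is trivial. In that case $\Psi$ is a character of $\Gal(F/K)$. By the choice of $M$ it is trivial on totally positive elements congruent to $1$ modulo $M$. The prime ideal theorem in $F$ then gives the main term.
\end{proof}

For each ideal in the trivial narrow ray class modulo $M$, fix a generator $\sigma\equiv1\bmod M$ with $\sigma/\sqrt{\N\sigma}$ in a fixed compact subset of $K_\RR^+$. Suppose that $Q\leq B$ is a fixed power of $B$. Let $\mathcal S$ be the set of pairs $(s,\sigma)$ in which $s\equiv1\bmod M$ is a positive integer, all primes dividing $\sigma$ lie in $\cP$, and $s\N\sigma$ is square-free and coprime to $M\N\xi_0$, with
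\[
s\N\sigma\leq Q,\qquad\tau(s\N\sigma)\leq\cL^7.
\]

\begin{lemma}\label{l:small}
We have $\displaystyle\sum_{(s,\sigma)\in\mathcal S}\frac{\kappa_s\varphi(s)}{s^2\N\sigma}\gg\cL^{\delta+\delta'}$.
\end{lemma}

\begin{proof}
Since $\sum_{n\leq B}\mu^2(n)\tau(n)\tau_3(n)/n\ll\cL^6$, we may ignore the condition on $\tau$. Detect the congruence and ray class conditions by characters $\chi_1,\chi_2$. The associated Dirichlet series is then an average of products $\prod_{p\nmid M\N\xi_0}(1+a_pp^{-1-t})$, where
\[
a_p=(1-1/p)\kappa_p\chi_1(p)+\sum_{\fp\in\cP,\ \N\fp=p}\chi_2(\fp).
\]
By Chebotarev's theorem, the product for the trivial characters is asymptotic to a positive multiple of $t^{-\delta-\delta'}$ as $t\to0^+$. Any other product is either identical to it, or is of smaller order because $\Re a_p$ has smaller mean. Karamata's Tauberian theorem \cite[Ch.~II.7]{Ten} now gives the result.
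\end{proof}

\subsection{Application of the trilinear estimate}

Take $\vartheta=1/(100m)$, take $c$ sufficiently small in terms of $m$, and put $L=B^{2c/3}$. Define $Q,E,U$ by \eqref{eq:par}. Let $H,T,X_0,X_1$ be powers of $2$ with
\begin{equation}\label{eq:dyadic}
\frac LE\leq H^m\leq\frac L{E^{1/2}},\quad1\leq T\leq E^{1/5},\quad L^{1/20}\leq X_0\leq L^{1/10},\quad L^{60}\leq X_1\leq L^{70}.
\end{equation}
There are $\gg\cL^4$ choices, and we fix one. Define $X_2,X_3$ by $X_1X_2=\sqrt B/T$ and $X_0X_3=T\sqrt B$. Let $\ve_1>0$ be a small constant, and let $\mathcal C_0,\mathcal C$ be the squares centred at $1$ with radii $\ve_1,\ve_1^2$. We look for
\[
\xi=\xi_0\,\varpi\,\sigma z\,\varpi_0w,\qquad b=s\lambda_0\lambda,
\]
subject to the following conditions.
\begin{itemize}
\item $(s,\sigma)\in\mathcal S$ and $\varpi,z,\varpi_0,w\in\cG$.
\item $\varpi_0\in X_0\mathcal C_0$, $\sigma z\in X_2\mathcal C$ and $w\in X_3\mathcal C$.
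\item $\varpi\in\Pi$, a maximal subset of $\cG\cap X_1\mathcal C$ with distinct norms.
\item $\lambda,\lambda_0\equiv1\bmod M$ are primes splitting completely in $F$. Both $\lambda/H$ and $\lambda_0sH/B_1$ lie in $[1,1+\ve_1^2]$, where $v_0B_1^m=v(\xi_0)B$.
\end{itemize}
Our squares contain no two associates, so $\#\Pi\gg X_1^2/\cL$. The norms of $\varpi_0,\varpi,z,w$ exceed $Q$, and they and $\lambda_0$ lie in five disjoint ranges. Hence $\xi$ is primitive and satisfies (i). Since $H\geq Q^{99}$, each $\xi$ with $v(\xi)=v_0b^m$ arises $O(1)$ times, even when the parameters \eqref{eq:dyadic} are allowed to vary.

Fix $b_0=s\lambda_0$. Put $r=v_0b_0^m$ and $y=\lambda^m$, so that $ry\asymp B$ and $r^{c/2}\leq L\leq r^c$. Let $\cR(n)$ count the tuples $(\varpi,\sigma,z,\varpi_0,w)$ with $v(\xi)=rn$ and $u(\xi)\in\cU_p$ for all $p\mid b_0$.

The last condition is a combination of $O(\cL^{7m})$ characters $\chi(u(\xi))$ modulo $b_0$, with coefficients bounded by $1$. Extend $\chi$ to a character of $(\fo/b_0)^\times$. As $\xi\equiv u(\xi)\bmod b_0$, we have $\chi(u(\xi))=\chi(\xi)$, which factorises. Thus $\cR(n)$ is a combination of $O(\cL^{7m})$ sums $R(n)$ in the variables $\varpi$, $\sigma z$ and $\xi_0\varpi_0w$. By \eqref{eq:dyadic}, Theorem \ref{t:tri} and Lemma \ref{l:shrink} apply to them, with $P=X_1^2/\sqrt2$. We take $Q_0=\cL^{40m}$.

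The indicator of $\cU_\lambda$ on $\FF_\lambda^\times$ is $\kappa(1)$ plus a bounded combination of fewer than $m$ non-principal characters. It follows that, for all but $O(Q^{31})$ values of $\lambda$, the number of tuples satisfying (ii) with $b=b_0\lambda$ is
\begin{equation}\label{eq:reduced}
\frac{\kappa(1)}{U_0}\sum_{q\leq Q_0}\ \sum_{ry<v(\xi)\leq r(y+U_0)}\Phi_q(\xi)+O(B\cL^{-10}).
\end{equation}
Here the inner sum is over tuples, and
\[
\Phi_q(\xi)=1_{r\mid v(\xi)}\,c_q\Big(\frac{v(\xi)}r-y\Big)\prod_{p\mid b_0}1_{u(\xi)\in\cU_p}.
\]

\subsection{The main term}

For fixed $\sigma$, let $\langle\Phi\rangle$ be the mean of $\Phi(\xi_0\sigma\zeta)$ over $\zeta$ in the compact group $\cH=\varprojlim\cH_f$.

\begin{lemma}\label{l:series}
We have $\langle|\Phi_q|\rangle\ll q\cL/r$ and $\sum_{q\leq Q_0}\langle\Phi_q\rangle\gg\kappa_s\varphi(s)/(rs)$.
\end{lemma}

\begin{proof}
We may assume that $\kappa_s>0$. The components of $\xi=\xi_0\sigma\zeta$ at different primes are independent. So $\langle\Phi_q\rangle=a(q)\langle\Phi_1\rangle$ for a multiplicative function $a$, which we consider only on integers coprime to $\lambda$.

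If $p\mid M$, then $v(\xi)$ is uniform on $v_0+M\ZZ_p$, since $\xi_0$ is primitive. As $b_0\equiv y\equiv1\bmod M$, the number $v(\xi)/r-y$ is uniform on $(M/v_0)\ZZ_p$. Thus $a(p^j)=\varphi(p^j)$ if $p^j\mid M/v_0$, and $a(p^j)=0$ otherwise. The factor of $\langle\Phi_1\rangle$ at $p$ is $1$.

If $p\mid b_0$, then $\xi$ is a uniformly distributed unit. Given that $p^m\mid v(\xi)$, the numbers $u(\xi)\in\ZZ_p^\times$ and $v(\xi)/r\in\ZZ_p$ are uniform and independent. So $a(p^j)=0$. The factor of $\langle\Phi_1\rangle$ is $\kappa_pp^{-m}(1\pm1/p)^{-1}$. Therefore
\[
\frac{\kappa_s\varphi(s)}{rs}\ll\langle\Phi_1\rangle\ll\frac\cL r,
\]
which gives the first assertion.

For the remaining $p$, the distribution of $v(\xi)$ is invariant under $\ZZ_p^\times$. Hence $a(p^j)=0$ for $j\geq2$, and $a(p)=(1-p\theta_p)/(p-1)$, where $\theta_p$ is the probability that $p\mid v(\xi)$. If $p\mid\N(\xi_0\sigma)$, then $\theta_p=0$. Otherwise $\theta_p=1/(p\pm1)$ and $|a(p)|\leq(p-1)^{-2}$. As $M$ is even, we get $\sum_qa(q)\gg1$. The tail satisfies
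\[
\sum_{q>Q_0}|a(q)|\leq Q_0^{-1/2}\sum_q|a(q)|q^{1/2}\ll Q_0^{-1/2}\tau(\N\sigma)=o(1).\qedhere
\]
\end{proof}

Let $A_1,A_2$ be large constants, and cut $X_0\mathcal C_0$ into squares of side $\asymp X_0\cL^{-A_1}$. Call a non-trivial character $\Psi$ of $\cH$ \emph{large} if its sum over the elements of $\cG$ in one of these squares exceeds $X_0^2\cL^{-A_2}$ in modulus. Here the \emph{level} of $\Psi$ is the least $f$ such that $\Psi$ factors through $\cH_f$, and we set $\Psi=0$ on elements not coprime to $f$. Call $b_0$ \emph{good} if no large character factors through $\cH_{rq}$ for any $q\leq Q_0$.

\begin{lemma}\label{l:good}
All but $O(B^{1/m}H^{-1}\cL^{-10})$ values of $b_0$ are good.
\end{lemma}

\begin{proof}
There are $O(B^6)$ characters of level at most $B^2$. For two distinct ones, $\Psi_1\bar\Psi_2$ has mean zero and period $O(B^4)$ on $1+M\fo$. So their Gram matrix on a square of side $x\geq B^{10}$ has norm $O(x^2)$. Choose $j\ll1$ with $X_0^j\geq B^{10}$. The $j$th power of the sum over a square has bounded coefficients, supported on elements of size $O(X_0^j)$. Hence
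\[
\sum_\Psi\Big|\sum_{\varpi_0}\Psi(\varpi_0)\Big|^{2j}\ll X_0^{4j},
\]
and there are $O(\cL^{2jA_2+2A_1})$ large characters of level at most $B^2$.

By Lemma \ref{l:SW}, each has level $f>\cL^{A_3}$, for any fixed $A_3$ and large $B$. If $f\mid rq=v_0qb_0^m$, then $b_0$ is divisible by the radical of $f/(f,v_0q)$. Since $b_0$ is square-free, this radical is at least $(\cL^{A_3}/v_0Q_0)^{1/m}$. We count its multiples $b_0\ll B^{1/m}/H$, sum over $q$ and the large characters, and take $A_3$ large.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{p:lower}}

Let $b_0$ be good, and fix $\sigma$ and $q\leq Q_0$. Put $x=\varpi z$, so that $|x|\ll X'=X_1X_2/\sqrt{\N\sigma}$. By \eqref{eq:dyadic}, both $X'^2$ and $X_3^2$ exceed $r$. Cut the ranges of $x$ and $w$ into squares of sides $X'\cL^{-A_1}$ and $X_3\cL^{-A_1}$.

Let $\Phi$ be $\Phi_q$ or $|\Phi_q|$. The function $\zeta\mapsto\Phi(\xi_0\sigma\zeta)$ on $\cH_{rq}$ is invariant under the subgroup of $m$th powers of rational classes congruent to $1$ modulo $qM$. This subgroup has order $\gg r\cL^{-7m-1}$, and so has index $O(rq^2\cL^{7m+1})$. Expand the function in characters $\Psi$ of the quotient. The coefficients are $O(q\cL/r)$, by Lemma \ref{l:series}. Two values of $x$ with the same image in the quotient have the same lattice $\Lambda_r(x)$. Orthogonality and Lemma \ref{l:lat}(c) therefore give
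\[
\sum_\Psi\Big|\sum_x\Psi(x)\Big|^2\ll q^2\cL^{7m+1}X'^4,
\]
and similarly for $w$. Since no $\Psi$ is large, the sum over any triple of squares satisfies
\[
\sum_{x,w,\varpi_0}\big(\Phi(\xi)-\langle\Phi\rangle\big)\ll\frac{B^2}{r\N\sigma}Q_0^3\cL^{7m+2-A_2}.
\]

There are $O(\cL^{6A_1})$ triples, and on each of them $v(\xi)$ varies by $O(B\cL^{-A_1})$. Those meeting the boundary of the region $ry<v(\xi)\leq r(y+U_0)$ contain $O(B^2\cL^{-A_1}/\N\sigma)$ tuples in all, since $\varpi_0$ is confined to two thin strips once $x,w$ are given. We use $\Phi=|\Phi_q|$ for these triples, and $\Phi=\Phi_q$ for those inside the region. Recall that $rU_0\asymp BQ_0^{-13}$. On taking $A_1$ large, and then $A_2$ large, \eqref{eq:reduced} becomes
\[
\frac{\kappa(1)}{U_0}\sum_\sigma\mathcal N_\sigma\sum_{q\leq Q_0}\langle\Phi_q\rangle+O(B\cL^{-10}),
\]
where $\mathcal N_\sigma$ is the number of $(\varpi,z,\varpi_0,w)$ in the region.

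For fixed $\varpi,z,w$, the region is a strip in the variable $\varpi_0/X_0$. It has width $\asymp U_0/y$ and passes within $O(\ve_1^2)$ of the centre of $\mathcal C_0$. Applying Lemma \ref{l:SW} to all four variables gives
\[
\mathcal N_\sigma\gg\frac{B^2U_0}{y\cL^4\N\sigma}.
\]
By Lemma \ref{l:series}, there is a constant $c_2>0$ such that \eqref{eq:reduced} is at least
\[
\frac{c_2B}{\cL^4}\cdot\frac{\kappa_s\varphi(s)}s\sum_{\sigma:\,(s,\sigma)\in\mathcal S}\frac1{\N\sigma}-O(B\cL^{-10}).
\]
There are $\gg H/\cL$ unexceptional primes $\lambda$, and $\gg B^{1/m}/(sH\cL)$ primes $\lambda_0$ for each $s$. We sum over these and over $s$, using Lemma \ref{l:small}. By Lemma \ref{l:good}, the omission of the $b_0$ that are not good is harmless. We obtain $\gg B^{1+1/m}\cL^{\delta+\delta'-6}$ elements $\xi$. Summing over the $\gg\cL^4$ choices in \eqref{eq:dyadic} proves the proposition.\qed

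\begin{proof}[Proof of Theorem \ref{t:cheb}]
Take $K=\QQ(i)$ and $\omega=i$, and replace $F$ by $F(i)$. Let $\cP$ consist of the primes of $K$ whose Frobenius restricts to an element of $C$, and let $\cU_p=\FF_p^\times$. Then $\delta=\partial$ and $\delta'=1$. A primitive Gaussian integer has only prime factors of degree one. So the lower bound follows from Proposition \ref{p:lower}, with $\xi_0=i$, $v_0=1$ and $B=\sqrt x/2$. The upper bound follows from Proposition \ref{p:upper}.
\end{proof}

\section{A solubility criterion and its applications}\label{s:local}

\subsection{Local solubility}

Let $\pi$ be as in Theorem \ref{t:main}, and let $K$ be the residue field of $D$. An affine change of the coordinate $t$ alters heights by a bounded factor, so we may assume that $D$ is the point $t=-\omega$. To $t=u/v$, in lowest terms with $v>0$, we attach $\xi=u+v\omega$.

Let $F\supset K(\mu_m)$ be a finite Galois extension of $\QQ$ over which the elements of $S_D$ and the geometric components of $\tilde Z$ are defined. Let $\cP$ be the set of primes of $K$ whose Frobenius has a fixed point on $S_D$. It has density $\delta_D(\pi)$. Spread everything out over $\ZZ_S$, for a finite set of primes $S$ containing $2$, the primes dividing $m$ and those ramified in $F$. For $p\notin S$ put
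\[
\cU_p=\{a\in\FF_p^\times:a\epsilon(z)\in\FF_p^{\times m}\text{ for some }z\in Z(\FF_p)\}.
\]

\begin{lemma}\label{l:local}
If $S$ is large enough, the following hold for $p\notin S$.
\begin{enumerate}
\item[(a)] If $p\nmid v\N\xi$, then $X_t(\QQ_p)\neq\emptyset$.
\item[(b)] Let $\fp\mid p$ divide $\xi$. If $\fp\in\cP$, then $X_t(\QQ_p)\neq\emptyset$. The converse holds when $\fp\,\|\,\xi$.
\item[(c)] Let $j=\ord_pv>0$. If $j<m$, then $X_t(\QQ_p)=\emptyset$. If $m\mid j$ and $up^j/v\in\cU_p$, then $X_t(\QQ_p)\neq\emptyset$. The converse holds when $j=m$.
\item[(d)] $\#\cU_p/(p-1)$ is the proportion of $\zeta\in\mu_m$ for which $\zeta\frob_p$ fixes a geometric component of $\tilde Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and the first part of (b), the fibre modulo $p$ has a geometrically irreducible component of multiplicity one. So the Lang--Weil estimates and Hensel's lemma apply.

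Suppose next that $m\mid j$ and that $a=up^j/v$ lies in $\cU_p$, by virtue of $z\in Z(\FF_p)$. On the residue disc of $z$ we have $a\epsilon=\rho^m$ for an analytic unit $\rho$, and $\rho x$ is one of a system of coordinates. A point with $\rho x=p^{j/m}$ has $\epsilon x^m=v/u$, and so lies on $X_t$.

The necessary conditions are variants of the sparsity criteria in \cite[\S2]{LS} and \cite[\S5]{BLS}. Let $h_i$ be local equations for the irreducible components of the fibre above $\infty$ or $D$, and let $m_i$ be their multiplicities. We may assume that the singular locus of each component is a union of subschemes smooth over $\ZZ_S$. A singular $\FF_p$-point then lifts to a $\ZZ_p$-point at which $h_i$ and $dh_i$ vanish. By Taylor's theorem, $p^2\mid h_i$ throughout its residue disc.

In (c), a point of $X_t(\QQ_p)$ satisfies $j=\sum_im_i\ord_ph_i$. Thus $j\geq m$. If $j=m$, exactly one $h_i$ is a non-unit, with $m_i=m$ and $\ord_ph_i=1$. So the point reduces into $Z$, and the equation $v/u=\epsilon x^m$ gives $up^m/v\in\cU_p$. In (b), the same argument applied to $\N(t+\omega)$ gives a smooth point on a component of multiplicity one. The geometric component through it is fixed by $\frob_\fp$.

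Finally, $a\in\cU_p$ if and only if the smooth variety $T^m=a\epsilon$ has an $\FF_p$-point. By Lang--Weil, this happens exactly when Frobenius fixes one of its geometric components. If $\alpha^m=a$, scaling $T$ by $\alpha$ identifies this Frobenius with $\alpha^{p-1}\frob_p$ acting on $\tilde Z$. As $\alpha$ runs over $\mu_{m(p-1)}(\bar\FF_p)$, both $\alpha^m\in\FF_p^\times$ and $\alpha^{p-1}\in\mu_m$ are uniformly distributed. This proves (d).
\end{proof}

By (d), we are in the setting of Section \ref{s:frob}, with $\delta=\delta_D(\pi)$ and $\delta'=\delta^*_\infty(\pi)$.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
A class in $\Br X\cap\pi^*\Br\QQ(t)$ is constant on each smooth fibre above a rational point. So the adelic points of such a fibre lie in $X(\A_\QQ)^{\mathrm{vert}}$, which proves the first assertion. The upper bound follows from Lemma \ref{l:local} and Proposition \ref{p:upper}.

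Now let $(x_p)\in X(\A_\QQ)^{\mathrm{vert}}$. Enlarge $S$ to contain the real place and the places at which we wish to approximate. Let $X^\circ$ be the union of the smooth fibres away from $\infty$ and $D$, and consider the finite group
\[
\mathcal A=\{\pi^*\mathrm{Cor}_{K/\QQ}(t+\omega,\chi):\chi\in\mathrm{Hom}(\Gal(F/K),\QQ/\ZZ)\}\subset\Br X^\circ.
\]
After a small perturbation, all $x_p$ lie in $X^\circ$ and $(x_p)$ is still orthogonal to $\mathcal A\cap\Br X$. Harari's formal lemma \cite[Cor.~2.6.1]{Har} states that we can then add finitely many places to $S$, and choose points $x_p\in X^\circ(\QQ_p)$ at the new places, so that
\[
\sum_{p\in S}\mathrm{inv}_p\,\alpha(x_p)=0\qquad(\alpha\in\mathcal A).
\]

Put $t_p=\pi(x_p)$. Let $v_0$ be the least positive integer with $v_0t_p\in\ZZ_p$ for all finite $p\in S$. Consider the id\`ele $\mathbf x$ of $K$ with components $v_0(t_p+\omega)$ above $S$ and $1$ elsewhere. The last display, together with the fact that $v_0$ is an $S$-unit, shows that $\mathbf x$ has trivial Artin symbol in $\Gal(F/K)^{\mathrm{ab}}$. By class field theory, $\mathbf x=\eta_0\N_{F/K}(\mathbf y)$ for some $\eta_0\in K^\times$ and some id\`ele $\mathbf y$ of $F$.

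Hecke's equidistribution theorem for the primes of $F$ gives $\eta\in F^\times$ such that $\eta/\mathbf y$ has the following properties. It is arbitrarily close to $1$ at the finite places above $S$. At infinity it is a positive real multiple of an element arbitrarily close to $1$. Elsewhere it is a unit, except at one prime of degree one, where it is a uniformiser.

Let $M$ be a large power of the product of the primes in $S$, and put $\xi_0=\eta_0\N_{F/K}(\eta)$. If the approximations are close enough, then $\xi_0$ is a primitive element of $\fo$ with $v(\xi_0)>0$ and $v(\xi_0)\equiv v_0\bmod M$. Its only prime factor outside $S$ lies in $\cP$, and $u(\xi_0)/v(\xi_0)$ is close to $t_p$ for every $p\in S$.

Apply Proposition \ref{p:lower} with the sets $v_0\cU_p$ and a small $\ve_0$. This gives $\gg B^{1+1/m}\cL^{\delta+\delta'-2}$ points $t=u(\xi)/v(\xi)$ of height $O(B)$. For $p\in S$ they are close to $t_p$, so $X_t(\QQ_p)\neq\emptyset$ by the implicit function theorem. For $p\notin S$ the same conclusion follows from Lemma \ref{l:local}. Rescaling $B$ completes the proof.
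\end{proof}

\begin{proof}[Proof of Corollary \ref{c:two}]
The divisor of $t$ on $X$ is divisible by $2$. So the normalised pullback of $X$ along $t=cs^2$ is \'etale over $X$, and is a standard fibration over the $s$-line. Its fibre above $0$ is smooth. Its fibre above $\infty$ has smooth support and multiplicity $m$, whence $\delta_\infty^*=1$. The only other fibre that can fail to be pseudo-split lies above $cs^2=1$, a point with residue field $K$. By hypothesis there is a smooth fibre which is everywhere locally soluble. We now apply Theorem \ref{t:main}, noting that $s\mapsto cs^2$ is at most two-to-one and that $H(cs^2)\ll H(s)^2$.
\end{proof}

\end{document}
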